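\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\floor}[1]{\lfloor#1\rfloor}
\DeclareMathOperator*{\EX}{\mathbb E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Inf}{Inf}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\start}{\mathrm{start}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DS}{\mathsf{DelayScheduling}}

\title{Scheduling with communication delays\\ via order-preserving embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
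\maketitle

\begin{abstract}
We study makespan minimization for precedence-constrained jobs on $m$ identical machines, where passing a result from one machine to another takes $c$ time units. We give a randomized polynomial-time algorithm with approximation ratio $O(\sqrt{\log c}\cdot\log\min\{c,m\})$. This improves the $O(\log c\cdot\log m)$ ratio of Davies, Kulkarni, Rothvoss, Tarnawski and Zhang [FOCS, 2020], and it is $O(\log^{3/2}c)$ for any number of machines. The algorithm extends the sandwiching embeddings, which Krauthgamer and Wagner introduced for sparsest $st$-cut, from two terminals to an arbitrary partial order.

We also prove that under the Small-Set Expansion Hypothesis the problem has no constant-factor approximation, even with unit jobs and unlimited machines. Under this hypothesis, that settles a question of Schuurman and Woeginger from 1999.
\end{abstract}

\section{Introduction}\label{sec:intro}

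When a computation is spread over several processors, a task cannot begin until the results it needs have reached its processor. A scheduler must therefore weigh parallelism against communication. The standard model for this tradeoff, scheduling with communication delays, goes back to Rayward-Smith \cite{Ray87} and to Papadimitriou and Yannakakis \cite{PY90}. Its approximability appears on Schuurman and Woeginger's list of ten open problems in scheduling \cite{SW99}, which asks in particular whether a constant factor is achievable. We study the basic version, in which all delays are equal, from both the algorithmic and the hardness side.

\paragraph{Communication delays.}
An instance of $\DS$, also written $P\mid\mathrm{prec},c\mid C_{\max}$, consists of a set $J$ of $n$ jobs with integer sizes $p_j\ge1$, a partial order $\prec$ on $J$, a number $m$ of machines, and an integer delay $c$. A schedule runs each job once and without interruption, from time $\start(j)\geq0$, and a machine runs one job at a time. Whenever $i\prec j$, it must satisfy
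\[
 \start(j)\ \ge\ \start(i)+p_i+
 \begin{cases}0&\text{if $i$ and $j$ share a machine;}\\ c&\text{otherwise.}\end{cases}
\]
The goal is to minimize the makespan, the time at which the last job ends. We denote the optimum by $\OPT$ and write $p(K)=\sum_{j\in K}p_j$, so that $\OPT\ge p(J)/m$. The case of unlimited machines is $m=n$. To keep logarithms positive we assume $c,m\ge2$.

\paragraph{Known approximation bounds.}
A single machine gives ratio $m$, and list scheduling gives ratio $O(c)$; see \cite{Gra66,GKMP08}. The best ratio known to us is $O(\log c\cdot\log m)$, due to Davies, Kulkarni, Rothvoss, Tarnawski and Zhang \cite{DKRTZ20}, who round a metric derived from the Sherali--Adams hierarchy by random clustering. They too ask whether a constant is possible. With unlimited machines their ratio is $O(\log c\cdot\log n)$, and the bounds known to us in terms of $c$ alone are linear in $c$. The known lower bounds are small constants. It is NP-hard to beat $5/4$ \cite{HLV94}, and a variant of the Unique Games Conjecture excludes $2-\varepsilon$ even without delays \cite{Sve11}.

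\paragraph{Sandwiching embeddings.}
Our starting point is the work of Krauthgamer and Wagner \cite{KW14} on sparse cuts that must separate two terminals $s,t$. They strengthen the relaxation so that one distinguished coordinate controls the distances to the terminals. They then round it by a \emph{sandwiching} map to the line, meaning one that places every vertex between $s$ and $t$, so that all its threshold cuts are feasible. In the semidefinite case this map is the distinguished coordinate plus a Gaussian projection, clipped and then repaired to meet the requirement. The repair is shown to keep distant points apart.

A sandwiching map is one that preserves a very simple partial order, with bottom $s$, top $t$, and no other relations. We carry out the same plan for the order $\prec$. The thresholds of an order-preserving map cut the jobs into consecutive phases, and communication is needed only between phases.

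\paragraph{Results.}
Our algorithmic result is an $O(\sqrt{\log c}\cdot\log\min\{c,m\})$-approximation for $\DS$. It is the better of two bounds, $O(\sqrt{\log c}\cdot\log m)$ and $O(\log^{3/2}c)$, which are stated in Theorems~\ref{thm:m} and~\ref{thm:c}. It improves the ratio of \cite{DKRTZ20} by a factor $\Omega(\sqrt{\log c})$ for every $m$, and removes the dependence on $m$ when $m>c$.

Both bounds rest on one embedding. We project a semidefinite solution in a Gaussian direction, and repair the projection by giving each job the largest value among itself and its nearby predecessors. This may move a job by order $\sqrt{\log c}$, much more than the distances we wish to preserve. However, the displacement is concentrated around its mean. The repaired map is thus essentially a deterministic coordinate plus a Gaussian projection, the form used in \cite{KW14}, and it still separates distant jobs.

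\medskip
Our second result, Theorem~\ref{thm:hard}, shows that the ratio cannot be a constant, assuming the Small-Set Expansion Hypothesis of Raghavendra and Steurer \cite{RS10}. In fact, for a fixed number of machines the trivial ratio $m$ is then optimal up to a universal constant, so a ratio polylogarithmic in $m$ must also depend on another parameter such as $c$. The proof is a reduction and does not use the embedding. We stress that this result is conditional, and that we do not determine how fast the best ratio grows with $c$.

\paragraph{Related Work.}
Maiti et al.\ \cite{MRSSV20} obtained polylogarithmic ratios for machines of different speeds. If jobs may be duplicated, ratio $O(\log c/\log\log c)$ is achievable \cite{LR02}. Super-constant hardness was previously proved for non-uniform delays, which may depend on the pair of jobs \cite{DKRSTZ22}.

Our relaxation is a semidefinite version of the distance constraints of \cite{DKRTZ20}, and the division into windows comes from there as well. Concentration of Gaussian maxima over small neighborhoods is also at the heart of the analysis of sparsest cut in \cite{ARV09}; see the exposition in \cite{Rot16}. Section~\ref{sec:c} uses Moser's resampling algorithm \cite{Mos09}, with a resampling oracle in the sense of Harvey and Vondr\'ak \cite{HV15}.

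The reduction builds on the subcube test of Bansal and Khot \cite{BK09}, and on the reductions from small-set expansion of Raghavendra, Steurer and Tulsiani \cite{RST12} and Manurangsi \cite{Man17}. The last of these gives a two-layer structure similar to ours, and our contribution is to stack arbitrarily many layers. A many-layer statement of this kind was put forward as a hypothesis by Bazzi and Norouzi-Fard \cite{BN15}. The Small-Set Expansion Hypothesis implies the Unique Games Conjecture. A proof of the latter was recently announced \cite{Ope26}, but as far as we know it does not establish the former.

\section{Basic machinery for delays}\label{sec:basic}

We collect here a few elementary facts. Their proofs are routine and appear in Appendix~\ref{app:proofs}.

\subsection{Schedules via clusterings}

Given a schedule, define the \emph{round} of job $j$ as $r(j)=\floor{\start(j)/c}$. The \emph{slot} of $j$ is the pair formed by its machine and its round.

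\begin{proposition}\label{prop:slots}
If $i\prec j$ lie in different slots, then $r(j)\ge r(i)+1$.
\end{proposition}

Conversely, a schedule can be built from a suitable partition of the jobs.

\begin{definition}
Given a partition of $J$ into \emph{clusters}, draw an arc from $K$ to $K'\ne K$ if $i\prec j$ for some $i\in K$ and $j\in K'$. The partition is a \emph{clustering} if this digraph is acyclic. Its \emph{depth} is the maximum of $\sum_a(p(K_a)+c)$ over directed paths $K_1,K_2,\ldots$
\end{definition}

\begin{lemma}\label{lem:list}
Given a clustering of depth $Z$, a schedule of makespan at most $p(J)/m+Z$ can be computed in polynomial time.
\end{lemma}

\begin{lemma}\label{lem:small}
One can compute in polynomial time a schedule whose makespan is at most $2\,\OPT$ whenever $\OPT<c$.
\end{lemma}

Our algorithms compute this schedule too, and output it if it is better. We may therefore assume in their analysis that $\OPT\ge c$.

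\subsection{Order-preserving maps}

\begin{definition}
Let $W\subseteq J$. A map $f:W\to\mathbb R$ is \emph{order-preserving} if $f(i)\le f(j)$ whenever $i\prec j$. Given maps $f_1,\ldots,f_k$, a \emph{cell} is a maximal subset of $W$ on which all of them are constant. A \emph{piece} is a connected component of a cell, where two jobs are adjacent if they are comparable.
\end{definition}

\begin{proposition}\label{prop:pieces}
Let $f_1,\ldots,f_k:W\to\{0,\ldots,Q\}$ be order-preserving. The arcs between pieces form an acyclic digraph, in which every path has at most $kQ+1$ pieces.
\end{proposition}

\subsection{Gaussian maxima}

The following bounds are standard; the second is a consequence of the Gaussian Poincar\'e inequality. See \cite[Sections 2.5 and 3.7]{BLM13}.

\begin{lemma}\label{lem:gauss}
Let $Z_1,\ldots,Z_N$ be centered and jointly Gaussian, each of variance at most $\sigma^2$. Then $\EX\max_aZ_a\le\sigma\sqrt{2\ln N}$ and $\Var(\max_aZ_a)\le\sigma^2$.
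\end{lemma}

As is customary, we ignore numerical precision in solving semidefinite programs and sampling Gaussians.

\section{$O(\sqrt{\log c}\cdot\log m)$-approximation}\label{sec:m}

We begin with the bound that depends on the number of machines.

\begin{theorem}\label{thm:m}
There is a randomized algorithm that, given an instance of $\DS$, runs in expected polynomial time and outputs a schedule of makespan $O(\sqrt{\log c}\cdot\log m)\cdot\OPT$.
\end{theorem}

\paragraph{SDP relaxation of $\DS$.}
Call a job \emph{short} if $p_j<c$, and \emph{long} otherwise. Each job has a unit vector $\mathbf x_j$, which stands for its slot, and a distinguished real coordinate $y_j$, which stands for its round.
\begin{equation}\tag{P}\label{sdp}
\boxed{\quad\begin{aligned}
\min\quad & T\\
\text{s.t.}\quad & \norm{\mathbf x_j}_2^2=1,\quad \ip{\mathbf x_i}{\mathbf x_j}\ge0 && \forall i,j\in J\\
& \textstyle\sum_{j\text{ short}}\ p_j\ip{\mathbf x_i}{\mathbf x_j}\le2c && \forall i\in J\\
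& y_j-y_i\ge\tfrac12\norm{\mathbf x_i-\mathbf x_j}_2^2 && \forall i\prec j\\
& y_j-y_i\ge\floor{p_i/c} && \forall i\prec j\\
& 0\le y_j\le T-\floor{p_j/c} && \forall j\in J
\end{aligned}\quad}
\end{equation}

\begin{lemma}\label{lem:relax}
The optimum of \eqref{sdp} is at most $\OPT/c$.
\end{lemma}
\begin{proof}
Take an optimal schedule and assign orthonormal vectors to its slots. Let $\mathbf x_j$ be the vector of the slot of $j$, let $y_j=r(j)$, and let $T=\OPT/c$. The short jobs of one slot run within an interval of length $2c$, which gives the second constraint. The third is Proposition~\ref{prop:slots}. The last two follow from $\floor{a}+\floor{b}\le\floor{a+b}$.
\end{proof}

\paragraph{Windows.}
Fix an optimal solution of \eqref{sdp}, and write $s_{ij}=\ip{\mathbf x_i}{\mathbf x_j}$. Set $\omega=10^{-5}$. The \emph{index} of a job $j$ is $\floor{y_j/\omega}$, and a \emph{window} is the set of all short jobs with a given index. Call two jobs of a window $W$ \emph{close} if $s_{ij}\ge\frac12$, and \emph{far} otherwise. The second and third constraints of \eqref{sdp} give the following facts.
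\begin{itemize}
\item[(W1)] For $i\in W$ and $a>0$, the jobs $j\in W$ with $s_{ij}\ge a$ have total size at most $2c/a$, and hence there are at most $2c/a$ of them.
\item[(W2)] If $i,j\in W$ are comparable, then $1-s_{ij}=\frac12\norm{\mathbf x_i-\mathbf x_j}_2^2\le\omega$.
\end{itemize}
Let $\Gamma(j)=\{i\in W:i\preceq j\}$. By these facts $|\Gamma(j)|\le4c$, and each job belongs to at most $4c$ of the sets $\Gamma(j)$.

\subsection{The embedding}

\begin{lemma}\label{lem:embed}
There is $Q=O(\sqrt{\log c})$ such that for every window $W$, one can sample in polynomial time an order-preserving map $f:W\to\{0,\ldots,Q\}$ with $\Pr[f(i)=f(j)]\le\frac12$ for every far pair $i,j$.
\end{lemma}

\begin{proof}
We construct $f$ in three steps.

\paragraph{Step 0: Gaussian projection.}
Projecting the vectors $\mathbf x_j$ would suffice for this section. We use a variant with a sparse covariance matrix, which will be needed in Section~\ref{sec:c}. Define $\Sigma\in\mathbb R^{W\times W}$ by
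\[
 \Sigma_{ij}=s_{ij}^2\cdot\mathbf 1\big[s_{ij}\ge\tfrac{\omega}{2c}\big]+2\omega\cdot\mathbf 1[i=j].
\]

\begin{claim}\label{clm:sigma}
The matrix $\Sigma$ is positive definite, and has at most $4c^2/\omega$ nonzero entries in each row.
\end{claim}
\begin{proof}
The matrix $(s_{ij}^2)$ is the Gram matrix of the vectors $\mathbf x_j\otimes\mathbf x_j$. The entries removed from it form a symmetric nonnegative matrix with row sums at most $\frac{\omega}{2c}\sum_{j\in W}s_{ij}\le\omega$, whose operator norm is therefore at most $\omega$. Thus $\Sigma-\omega I$ is positive semidefinite. The bound on the nonzero entries is (W1).
\end{proof}

Let $(Y_j)_{j\in W}$ be a centered Gaussian vector with covariance $\Sigma$. Then $\Var Y_j\le2$. For $i\neq j$ we have $\Var(Y_i-Y_j)=2+4\omega-2\Sigma_{ij}$, so by (W2) and the definition of a far pair,
\begin{equation}\label{eq:var}
 \Var(Y_i-Y_j)\le8\omega\ \text{ if $i,j$ are comparable},\qquad
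 \Var(Y_i-Y_j)\ge1\ \text{ if $i,j$ are far}.
\end{equation}

\paragraph{Step 1: Restoring the order.}
Define
\[ \Psi(j)=\max_{i\in\Gamma(j)}Y_i . \]
This map is order-preserving, because $i\prec j$ implies $\Gamma(i)\subseteq\Gamma(j)$. The displacement of job $j$ is
\[ X_j=\Psi(j)-Y_j=\max_{i\in\Gamma(j)}(Y_i-Y_j)\ \ge0. \]
Let $h_j=\EX X_j$. By \eqref{eq:var} and Lemma~\ref{lem:gauss},
\begin{equation}\label{eq:disp}
 0\le h_j\le\sqrt{16\omega\ln(4c)}\le\sqrt{\ln(4c)},\qquad \Var X_j\le8\omega .
\end{equation}
Thus $\Psi(j)$ equals $h_j+Y_j$ up to an error of small constant variance.

\paragraph{Step 2: Clipping.}
Let $H=6+\lceil\sqrt{\ln(4c)}\,\rceil$, and let $\bar\Psi(j)$ be the point of $[-H,H]$ nearest to $\Psi(j)$. Define
\[ f(j)=\floor{20\,(\bar\Psi(j)+H)},\qquad Q=40H. \]
Clipping and rounding are nondecreasing, so $f$ is order-preserving, with values in $\{0,\ldots,Q\}$.

Fix a far pair $i,j$ and consider three events.
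\begin{itemize}
\item $\mathcal E_1$: $|X_i-h_i|>\frac1{20}$ or $|X_j-h_j|>\frac1{20}$. By \eqref{eq:disp} and Chebyshev's inequality, its probability is at most $2\cdot400\cdot8\omega=0.064$.
\item $\mathcal E_2$: $|Y_i|>5$ or $|Y_j|>5$. Its probability is at most $2\cdot\frac2{25}=0.16$.
\item $\mathcal E_3$: $|Y_i-Y_j+h_i-h_j|\le\frac3{20}$. By \eqref{eq:var}, the density of $Y_i-Y_j$ is at most $1/\sqrt{2\pi}$, so this event has probability at most $0.12$.
\end{itemize}
With probability more than $\frac12$ none of them occurs. In that case $\Psi(i)$ and $\Psi(j)$ lie in $[-H,H]$ and differ by more than $\frac1{20}$, hence $f(i)\ne f(j)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:m}}

The next lemma combines the windows into a schedule. It will serve for both algorithms.

\begin{lemma}\label{lem:assemble}
Suppose that for each window $W$ we are given $k\geq1$ order-preserving maps $W\to\{0,\ldots,Q\}$, all of whose pieces have total size at most $8c+2p(W)/m$. Then a schedule of makespan $O(kQ)\cdot\OPT$ can be computed in polynomial time.
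\end{lemma}
\begin{proof}
Let the clusters be the pieces of all windows, and the long jobs as singletons. All jobs of a cluster have the same index, and the index never decreases along an arc. Since $1/\omega$ is an integer, an arc leaving a long job $i$ raises the index by at least $\floor{p_i/c}/\omega>0$. Together with Proposition~\ref{prop:pieces}, this shows that we have a clustering.

Consider a directed path of clusters. By the above and the last constraint of \eqref{sdp}, its long jobs satisfy $\sum_i\floor{p_i/c}\le T$. Each has $p_i+c\le3c\floor{p_i/c}$, so they contribute at most $3cT$ to the depth. The path also contains at most $kQ+1$ pieces from each of at most $T/\omega+1$ windows. The depth is therefore at most
\[
 3cT+(kQ+1)\Big(9c\big(\tfrac T\omega+1\big)+\tfrac{2p(J)}m\Big).
\]
Each of $cT$, $c$ and $p(J)/m$ is at most $\OPT$. Now apply Lemma~\ref{lem:list}.
\end{proof}

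Let $k=\lceil2\log_2m\rceil+1$. For each nonempty window $W$, sample $k$ independent maps from Lemma~\ref{lem:embed}. Let $F$ be the sum of $p_ip_j$ over the ordered far pairs that share a cell. Then $\EX F\le2^{-k}p(W)^2\le p(W)^2/(2m^2)$. Repeat the sampling until $F\le p(W)^2/m^2$, which takes at most two attempts in expectation.

Suppose that a cell $K$ has $p(K)>8c$. By (W1), the jobs close to any given job have total size at most $4c$. Hence $F\ge p(K)(p(K)-4c)\ge p(K)^2/2$, and so $p(K)\le2p(W)/m$. Lemma~\ref{lem:assemble} thus applies, and gives makespan $O(\sqrt{\log c}\cdot\log m)\cdot\OPT$. \qed

\section{$O(\log^{3/2}c)$-approximation for any number of machines}\label{sec:c}

We now remove the dependence on $m$.

\begin{theorem}\label{thm:c}
There is a randomized algorithm that, given an instance of $\DS$, runs in expected polynomial time and outputs a schedule of makespan $O(\log^{3/2}c)\cdot\OPT$.
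\end{theorem}

The previous argument bounds the sizes of whole cells, and this requires more maps as the window grows. Here we bound only the pieces. That is a local requirement, so $O(\log c)$ maps will suffice by the local lemma. Fix a window $W$ throughout.

\subsection{Critical pairs}

Call a pair $i,j\in W$ \emph{critical} if $\frac13\le s_{ij}<\frac12$. By (W1), each job is in at most $6c$ critical pairs.

\begin{lemma}\label{lem:critical}
If no cell contains a critical pair, then every piece has total size at most $4c$.
\end{lemma}
\begin{proof}
Let $i$ belong to a piece. By (W1) it suffices to show that all jobs of the piece are close to $i$. Otherwise, take a path of successively comparable jobs inside the piece from $i$ to a job far from $i$, and let $j$ be the first far job on it. The job before $j$ is at Euclidean distance at most $1$ from $\mathbf x_i$. By (W2), the last step has length at most $\sqrt{2\omega}<0.1$. Hence $\norm{\mathbf x_i-\mathbf x_j}_2\le1.1$, which gives $s_{ij}\ge\frac13$. So $i,j$ is a critical pair within a cell.
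\end{proof}

\subsection{Resampling a Gaussian vector}

Let $\Delta=768c^5/\omega$ and $k=\lceil\log_2(8\Delta)\rceil=O(\log c)$. The \emph{state} consists of $k$ independent copies of the vector $Y$, and it determines $k$ maps as in Lemma~\ref{lem:embed}. For every critical pair $i,j$ define the \emph{bad event} that $i$ and $j$ share a cell. It has probability at most $2^{-k}\le1/(8\Delta)$, and depends only on the coordinates in its \emph{support} $\Gamma(i)\cup\Gamma(j)$.

Call two bad events \emph{adjacent} if $\Sigma_{uv}\ne0$ for some $u$ in the first support and some $v$ in the second. In particular, each event is adjacent to itself. Using Claim~\ref{clm:sigma}, the number of events adjacent to a given one is at most $8c\cdot(4c^2/\omega)\cdot4c\cdot6c=\Delta$.

To \emph{resample} an event with support $B$, do the following independently in each of the $k$ copies. Draw a fresh centered Gaussian vector $Y'_B$ with covariance $\Sigma_{BB}$, and set
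\[ Y\ \leftarrow\ Y+\Sigma_{WB}\,\Sigma_{BB}^{-1}\,(Y'_B-Y_B). \]

\begin{claim}\label{clm:oracle}
Resampling a bad event $\mathcal A$ does not affect the events that are not adjacent to it. If the state has its original distribution conditioned on $\mathcal A$, then after the resampling it has its original distribution.
\end{claim}
\begin{proof}
A coordinate $v$ changes only if $\Sigma_{vu}\ne0$ for some $u\in B$, which proves the first assertion. The residual $Y-\Sigma_{WB}\Sigma_{BB}^{-1}Y_B$ is uncorrelated with $Y_B$, and hence independent of it. Conditioning on $\mathcal A$ therefore leaves the distribution of the $k$ residuals unchanged. Resampling keeps the residuals and replaces each $Y_B$ by an independent copy.
\end{proof}

\begin{lemma}\label{lem:lll}
A state in which no bad event holds can be found in expected polynomial time.
\end{lemma}
\begin{proof}
We follow Moser's argument \cite{Mos09}. The procedure $\mathrm{Fix}(\mathcal A)$ resamples $\mathcal A$, and then, as long as some event adjacent to $\mathcal A$ holds, calls $\mathrm{Fix}$ on the first such event. Starting from a random state, scan the $N\le n^2$ bad events once, in a fixed order, and call $\mathrm{Fix}$ on each one that holds when it is reached.

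Suppose that an event $\mathcal E$ holds when a call $\mathrm{Fix}(\mathcal A)$ returns. Then no event adjacent to $\mathcal E$ was resampled during this call. Indeed, consider the last such resampling. The event $\mathcal E$ was false when the call that performed it returned, and could not change afterwards. It follows that $\mathcal E\ne\mathcal A$ and that $\mathcal E$ held before the call. Thus no bad event holds when the scan ends.

The first $a$ calls form an ordered forest. The sequence of events they resample is determined by the set of roots, the shape of the forest, and a choice among at most $\Delta$ events for each non-root. So there are at most $2^N4^a\Delta^a$ possible sequences. A given sequence can occur only if, when its events are resampled in order, each one holds just before its turn. By Claim~\ref{clm:oracle} and induction, this has probability at most $(8\Delta)^{-a}$. Hence the probability of at least $a$ calls is at most $2^{N-a}$.
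\end{proof}

\subsection{Proof of Theorem~\ref{thm:c}}

Apply Lemma~\ref{lem:lll} to each nonempty window. By Lemma~\ref{lem:critical}, all pieces have total size at most $4c$. Lemma~\ref{lem:assemble}, with $k=O(\log c)$ and $Q=O(\sqrt{\log c})$, gives the required schedule. \qed

\section{Hardness of constant-factor approximation}\label{sec:hard}

For a regular graph $G=(V,E)$ and $S\subseteq V$, let $\Phi(S)$ be the probability that a random neighbor of a random vertex of $S$ lies outside $S$.

\begin{hypothesis}[Small-Set Expansion \cite{RS10}]\label{hyp:sse}
For every $\eta>0$ there is $\delta\in(0,1)$ such that it is NP-hard to distinguish the following two cases for a regular graph $G$.
\begin{itemize}
\item Yes: some $S\subseteq V$ with $|S|=\delta|V|$ has $\Phi(S)\le\eta$.
\item No: every $S\subseteq V$ with $|S|=\delta|V|$ has $\Phi(S)\ge1-\eta$.
\end{itemize}
\end{hypothesis}

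\begin{theorem}\label{thm:hard}
Assume Hypothesis~\ref{hyp:sse}. For every fixed $m\ge40$, it is NP-hard to approximate $\DS$ on $m$ machines within a factor smaller than $m/160$, even with unit jobs. It is also NP-hard to approximate the problem with unit jobs and unlimited machines within any constant factor.
\end{theorem}

We derive this from a statement about layered graphs.

\begin{theorem}\label{thm:layers}
Assume Hypothesis~\ref{hyp:sse}, and fix integers $L\ge1$, $q\ge2$ and a rational $\alpha\in(0,\frac12]$. Consider digraphs with layers $J_0,\ldots,J_L$ of a common size $N$ divisible by $q$, in which every arc goes from a layer to the next one. It is NP-hard to distinguish the following two cases.
\begin{itemize}
\item Yes: the vertices can be colored by $\Z_q\cup\{*\}$ so that the head of each arc has either the color of its tail or the color $*$. In each layer, every color in $\Z_q$ is used at most $(\frac1q+\alpha)N$ times, and $*$ at most $\alpha N$ times.
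\item No: for every $t\geq1$ and $U\subseteq J_{t-1}$ with $|U|\ge\alpha N$, more than $(1-\alpha)N$ vertices of $J_t$ have an in-neighbor in $U$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Take $q=m$, $\alpha=1/m$ and $L=\floor{m/20}\ge m/40$. Let the vertices be unit jobs, ordered by reachability, and set $c=(L+1)N/m\le N/10$.

In the Yes case, all predecessors of a job of color $a\in\Z_q$ have color $a$. Run each such color on its own machine, layer by layer, which takes time at most $2c$. Wait $c$ time units, and then run the at most $c$ jobs of color $*$ on one machine. The makespan is at most $4c$.

In the No case, consider a schedule on any number of machines. We show by induction on $t$ that at least $N/2$ jobs of $J_t$ have round at least $t$. This is trivial for $t=0$. Given such jobs in $J_{t-1}$, group them by slot. Each group has at most $c\le N/10$ jobs, so the groups can be divided into two sets $U_1,U_2$ of at least $N/5$ jobs each. At least $(1-2\alpha)N\ge N/2$ jobs of $J_t$ have a predecessor in both sets. One of these two predecessors is in a different slot from the job itself, so by Proposition~\ref{prop:slots} the job has round at least $t$.

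The makespan in the No case is thus at least $Lc$, and the gap is $L/4\ge m/160$. Since the No case allows any number of machines and $m$ is arbitrary, the second assertion follows too.
\end{proof}

\paragraph{Remark.}
Merging $*$ into the last color gives a balanced coloring, up to an error $q\alpha$, that never decreases along arcs. Thus Theorem~\ref{thm:layers} also yields the $k$-partite hypothesis of \cite{BN15} from Hypothesis~\ref{hyp:sse}. They used it to rule out constant-factor approximation for precedence-constrained scheduling on machines of different speeds.

\subsection{The reduction}

We need two tools. For a function $F$ on a product space $(\Omega,\nu)^R$, let $F=\sum_{I\subseteq[R]}F_I$ be its orthogonal (Efron--Stein) decomposition, and let
\[ \Inf_i^{\le D}(F)=\sum_{I\ni i,\ |I|\le D}\norm{F_I}_2^2 . \]
This quantity is convex in $F$. If $F$ takes values in $[0,1]$, it is at most $1$, and its sum over $i$ is at most $D$. The first tool is a qualitative form of the ``It Ain't Over Till It's Over'' theorem.

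\begin{theorem}[{\cite[Theorem 4.9]{MOO10}}]\label{thm:moo}
For every finite probability space $(\Omega,\nu)$ and $\varepsilon,\zeta\in(0,1)$, there are $\kappa,\tau>0$ and $D\in\mathbb N$ such that the following holds for all $R$. Let $F:\Omega^R\to[0,1]$ satisfy $\EX F\ge\zeta$ and $\Inf_i^{\le D}(F)\le\tau$ for all $i$. Draw $y\sim\nu^R$ and erase each coordinate independently with probability $\varepsilon$. Then with probability at least $1-\zeta$, the expectation of $F$ given the unerased coordinates is at least $\kappa$.
\end{theorem}

The second tool restates the No case for functions; its proof is in Appendix~\ref{app:proofs}. We write $G$ also for the random-walk operator of the graph, use the uniform measure on $V$, and assume $\delta|V|\ge2$.

\begin{lemma}\label{lem:sse}
In the No case of Hypothesis~\ref{hyp:sse}, if $M\in\mathbb N$ and $u:V\to[0,1]$ has $\EX u\le M\delta$, then $\norm{Gu}_2^2\le9M^2\eta\delta$.
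\end{lemma}

\paragraph{Parameters.}
Set
\[ \beta=\frac{\alpha^3}{64},\qquad \Lambda=\Big\lceil\frac2\beta\ln\frac1\alpha\Big\rceil,\qquad \varepsilon=\frac{\beta}{4\Lambda L}. \]
The alphabet $\Omega_0$ consists of a \emph{blank} $\bot$, of probability $1-\beta$, and the \emph{tags} $\Z_q$, each of probability $\beta/q$. Call this distribution $\nu_0$. For $1\le t\le L$, obtain $\Omega_t$ from $\Omega_{t-1}$ by adding a new symbol $\star_t$, called a \emph{star}. The distribution $\nu_t$ gives $\star_t$ with probability $\varepsilon$, and a sample of $\nu_{t-1}$ otherwise. Under every $\nu_t$,
\begin{equation}\label{eq:symbols}
 \Pr[\text{tag}]\ge\beta/2,\qquad \Pr[\text{star}]\le L\varepsilon,\qquad \Pr[\text{not blank}]\le2\beta .
\end{equation}
Choose $\kappa\in(0,1)$, $\tau$ and $D$ so that Theorem~\ref{thm:moo} holds for all of $\nu_0,\ldots,\nu_{L-1}$, with this $\varepsilon$ and with $\zeta=\alpha/4$. Choose an integer $d\ge2$ with $(1-\kappa)^d\le\alpha/4$, and set
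\[
 \gamma=\frac{\alpha}{16\Lambda d^{L+1}},\qquad M=\Big\lceil\frac D\gamma\Big\rceil,\qquad
 \eta=\min\Big\{\gamma,\ \frac{\alpha\tau^2}{144M^2\Lambda}\Big\}.
\]
Finally, take $\delta$ from Hypothesis~\ref{hyp:sse} and let $R=\lceil\Lambda/\delta\rceil$, so that $\Lambda\le R\delta\le2\Lambda$. All these parameters are constants.

\paragraph{Points and children.}
Let $G$ be the input graph. A \emph{point} of level $t$ is a pair $(A,x)\in V^R\times\Omega_t^R$. A random point has $A$ uniform and, independently, $x\sim\nu_t^R$. The \emph{signature} of a point is the multiset of pairs $(A_i,x_i)$ with $x_i\ne\bot$.

For $t\ge1$, a random \emph{child} $(B,y)$ of $(A,x)$ is the point of level $t-1$ drawn as follows, independently in each coordinate.
\begin{itemize}
\item With probability $\gamma$, the vertex $B_i$ is uniform in $V$. Otherwise it is a random neighbor of $A_i$. We denote this by $B\sim A$.
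\item If $x_i=\star_t$ then $y_i$ is drawn from $\nu_{t-1}$. Otherwise $y_i=x_i$.
\end{itemize}
A random child of a random point is a random point of level $t-1$. Since blanks remain blank, the distribution of the child's signature depends only on the parent's signature.

\paragraph{The layers.}
Starting from a point of level $t$, draw $d$ independent children, then $d$ children of each of them, and so on down to level $0$. The resulting $d$-ary tree, with each node labeled only by its signature, is a \emph{type} of level $t$. Its distribution depends only on the signature of the starting point. The $d$ subtrees below the root are its \emph{child types}. Let $\pi_t$ be the distribution of the type when the starting point is random.

This experiment involves a constant number of vertices. So we can enumerate its outcomes in polynomial time, and their probabilities are multiples of $1/N$ for some polynomially bounded multiple $N$ of $q$. The layer $J_t$ contains $N\pi_t(\theta)$ copies of each type $\theta$. Every copy of $\theta$ receives an arc from every copy of each of its child types.

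\subsection{Case I: A non-expanding set}

Let $|S|=\delta|V|$ and $\Phi(S)\le\eta$. The \emph{value} of a signature is the sum in $\Z_q$ of the tags that are paired with vertices of $S$. Give a type the color $a$ if all the signatures in its tree have value $a$, and the color $*$ if they are not all equal. The condition on arcs is then immediate.

Draw a type from $\pi_t$, together with its underlying tree of points. If some coordinate of the root has its vertex in $S$ and carries a tag, then the value of the root is uniform. By \eqref{eq:symbols}, this fails with probability at most $(1-\delta\beta/2)^R\le e^{-\Lambda\beta/2}\le\alpha$. Hence each color in $\Z_q$ has probability at most $\frac1q+\alpha$.

The color can be $*$ only if one of the following happens.
\begin{itemize}
\item Some coordinate of the root has its vertex in $S$ and carries a star. This has probability at most $R\delta L\varepsilon\le\alpha/2$.
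\item Along one of the at most $d^{L+1}$ edges of the tree, the vertex in some coordinate enters or leaves $S$. For one edge and one coordinate, the probability is at most $2\delta(\eta+\gamma)\le4\delta\gamma$. The total is at most $4R\delta\gamma d^{L+1}\le\alpha/2$.
\end{itemize}
Indeed, if neither happens, then all points of the tree have vertices of $S$ in the same coordinates, and the same symbols there. Thus the color $*$ has probability at most $\alpha$.

\subsection{Case II: No non-expanding set}

Let $U\subseteq J_{t-1}$ with $|U|\ge\alpha N$. For a point $(B,y)$ of level $t-1$, let $F(B,y)$ be the probability that a type drawn from this point has a copy in $U$. Then $\EX F\ge\alpha$. Moreover, $F$ depends only on the signature. It is therefore invariant under permuting the $R$ coordinates, and it does not depend on $B_i$ when $y_i=\bot$. For $A\in V^R$ define
\[ F^A(y)=\EX_{B\sim A}F(B,y). \]
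The next two claims show that Theorem~\ref{thm:moo} applies to $F^A$ for most $A$.

\begin{claim}\label{clm:mean}
$\Pr_A[\EX_yF^A(y)<\alpha/2]\le\alpha/8$.
\end{claim}
\begin{proof}
Let $\bar F(B)=\EX_yF(B,y)$. For each $y$, take the orthogonal decomposition $F(\cdot,y)=\sum_IF_I(\cdot,y)$ over $V^R$. The component $F_I(\cdot,y)$ vanishes unless $y_i\ne\bot$ for all $i\in I$. By \eqref{eq:symbols} and the Cauchy--Schwarz inequality,
\[ \norm{\bar F_I}_2^2=\norm{\EX_yF_I(\cdot,y)}_2^2\le(2\beta)^{|I|}\EX_y\norm{F_I(\cdot,y)}_2^2 . \]
Summing over $I\ne\emptyset$ gives $\Var\bar F\le2\beta$. The function $A\mapsto\EX_yF^A(y)=\EX_{B\sim A}\bar F(B)$ has the same mean as $\bar F$, and no larger variance. By Chebyshev's inequality, the probability in question is at most $8\beta/\alpha^2=\alpha/8$.
\end{proof}

\begin{claim}\label{clm:inf}
$\Pr_A[\exists i:\ \Inf_i^{\le D}(F^A)>\tau]\le\alpha/8$.
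\end{claim}
\begin{proof}
Let $w_i(B)=\Inf_i^{\le D}(F(B,\cdot))$, so that $w_i(B)\in[0,1]$ and $\sum_iw_i(B)\le D$. By convexity,
\[ \Inf_i^{\le D}(F^A)\le\bar w_i(A):=\EX_{B\sim A}w_i(B). \]
Fix $i$ and all coordinates of $A$ other than the $i$th. Let $u(b)$ be the expectation of $w_i(B)$ when $B_i=b$ and the other coordinates of $B$ are drawn as in $B\sim A$. Then $\bar w_i(A)=(1-\gamma)(Gu)(A_i)+\gamma\EX u$.

To bound $\EX u$, let $B_i$ be uniform, and let $I$ be the set of the other coordinates in which the step $B\sim A$ chose the uniform option. Condition on $I$ and on the coordinates of $B$ outside $I\cup\{i\}$. The coordinates in $I\cup\{i\}$ are independent and uniform, and $F$ is invariant under permutations. Hence $w_j(B)$ has the same expectation for all $j\in I\cup\{i\}$, and this expectation is at most $D/(|I|+1)$. Since $|I|$ is binomial with parameters $R-1$ and $\gamma$,
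\[ \EX u\le D\cdot\EX\frac1{|I|+1}=D\cdot\frac{1-(1-\gamma)^R}{\gamma R}\le M\delta . \]
We also have $(\EX u)^2=(\EX Gu)^2\le\norm{Gu}_2^2$. By convexity of the square and Lemma~\ref{lem:sse},
\[ \EX_{A_i}\bar w_i(A)^2\le\norm{Gu}_2^2\le9M^2\eta\delta . \]
Averaging over the other coordinates and summing over $i$ gives $\EX_A\sum_i\bar w_i(A)^2\le18M^2\Lambda\eta\le\alpha\tau^2/8$. The claim follows from Markov's inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:layers}}

Case I gives the Yes case. For the No case, continue with the notation of Case II, and let $(A,x)$ be a random point of level $t$. The string $x$ is distributed as a sample of $\nu_{t-1}^R$ in which each coordinate is erased, that is, replaced by $\star_t$, with probability $\varepsilon$. Given $(A,x)$, the $d$ child types are independent. Each has a copy in $U$ with probability equal to the expectation of $F^A$ given the unerased coordinates of $x$.

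By Claims~\ref{clm:mean} and~\ref{clm:inf} and Theorem~\ref{thm:moo}, this probability is at least $\kappa$, except on a set of points of measure at most $\alpha/8+\alpha/8+\alpha/4$. When it is at least $\kappa$, all $d$ child types miss $U$ with probability at most $(1-\kappa)^d\le\alpha/4$. Hence at most $\frac34\alpha N$ vertices of $J_t$ have no in-neighbor in $U$. \qed

\section{Concluding remarks}

Our results place the best ratio for $\DS$ between $\omega(1)$, conditionally, and $O(\log^{3/2}c)$. The upper bound is a product of two losses. Making one Gaussian projection order-preserving costs $\sqrt{\log c}$ phases, and $\log c$ projections are used to make the pieces small. We do not know whether the projections can share their phases, which could bring the ratio down to $O(\log c)$.

On the hardness side, it would be desirable to assume only $\mathrm P\ne\mathrm{NP}$. The hypothesis enters only through Theorem~\ref{thm:layers}, so an unconditional proof of that theorem would suffice.

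\appendix

\section{Deferred Proofs from Sections~\ref{sec:basic} and~\ref{sec:hard}}\label{app:proofs}

\begin{proof}[Proof of Proposition~\ref{prop:slots}]
If $i$ and $j$ are on different machines, then $\start(j)\ge\start(i)+c$. If they are on the same machine, then their rounds differ, and $r(j)\ge r(i)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:list}]
This is Graham's argument \cite{Gra66}. A cluster becomes \emph{ready} $c$ time units after all its in-neighbors have ended, or at time $0$ if it has none. Whenever a machine is idle and an unstarted cluster is ready, run that cluster on it, with its jobs in an order consistent with $\prec$. The resulting schedule is feasible.

Form a path backwards from the last cluster to end, moving each time to the in-neighbor that ends last. The execution intervals of the clusters on this path, each extended by $c$, have total length at most $Z$. At any other time before the schedule ends, some cluster of the path is ready but has not started, so all machines are busy. These times total at most $p(J)/m$.
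\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
Treat each connected component of the comparability graph of $J$ as a single job, and assign the components greedily to the least loaded machine. If $\OPT<c$, an optimal schedule runs every comparable pair on one machine, so each component has total size at most $\OPT$. The greedy makespan is then at most $p(J)/m+\OPT\le2\,\OPT$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pieces}]
If $i\prec j$ lie in different pieces, then they lie in different cells. Hence $f_a(i)\le f_a(j)$ for all $a$, with at least one strict inequality. The sum $f_1+\cdots+f_k$ is constant on each piece, takes values in $\{0,\ldots,kQ\}$, and thus strictly increases along every arc.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sse}]
Let $z=\delta|V|$. In the No case, every set $S$ of size $z$ satisfies $\ip{\mathbf 1_S}{G\mathbf 1_S}\le\eta\delta$. Consequently $\ip{\mathbf 1_{S'}}{G\mathbf 1_{S''}}\le\eta\delta$ whenever $|S'|,|S''|\le z/2$.

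Consider the polytope of functions $V\to[0,1]$ with mean at most $M\delta$. Its vertices are the indicators of sets of size at most $Mz$. Since $\floor{z/2}\ge z/3$, each such set splits into at most $3M$ parts of size at most $z/2$. By bilinearity, $\ip{v}{Gu}\le9M^2\eta\delta$ for all $u,v$ in the polytope. The function $v=Gu$ belongs to the polytope, and the lemma follows.
\end{proof}

\providecommand{\etalchar}[1]{$^{#1}$}
\end{document}
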